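\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,bm}
\usepackage[margin=3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\cO}{\mathcal O}\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}\newcommand{\cN}{\mathcal N}
\newcommand{\fS}{\mathfrak S}\newcommand{\fp}{\mathfrak p}
\newcommand{\mZ}{\mathbb Z}
\newcommand{\Z}{\mathsf Z}\newcommand{\T}{\mathsf T}
\newcommand{\D}{\mathsf D}\newcommand{\W}{\mathsf W}
\newcommand{\bZ}{\bar{\mathsf Z}}\newcommand{\bW}{\bar{\mathsf W}}
\newcommand{\za}{\mathsf a}\newcommand{\zb}{\mathsf b}
\newcommand{\zc}{\mathsf c}\newcommand{\ze}{\mathsf e}
\newcommand{\zf}{\mathsf f}\newcommand{\zm}{\mathsf m}
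\newcommand{\zs}{\mathsf s}
\newcommand{\bi}{{\bm i}}\newcommand{\bj}{{\bm j}}
\newcommand{\bk}{{\bm k}}\newcommand{\bg}{{\bm g}}
\newcommand{\br}{{\bm r}}
\newcommand{\bla}{{\bm\lambda}}\newcommand{\bnu}{{\bm\nu}}
\newcommand{\al}{\alpha}\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}\newcommand{\ot}{\otimes}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rank}{rank}\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\sgn}{sgn}

\title[RoCK blocks of Schur algebras]{RoCK blocks, Schur algebras and deformed zigzag algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20G43; Secondary 20C08, 20C30}

\begin{document}

\begin{abstract}
We prove the conjecture of Kleshchev and Muth that a RoCK block of a classical or quantised Schur algebra is Morita equivalent to an extended zigzag Schur algebra. There is no restriction on the field, the weight or the quantum characteristic $e\ge2$, and Weyl modules are matched with standard modules by taking $e$-quotients. The equivalence also holds over the $p$-adic integers, once the zigzag relations are deformed. In particular, Evseev's wreath product theorem and the Evseev--Kleshchev description of RoCK blocks of symmetric groups both lift to $\mZ_p$, for arbitrary defect groups.
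\end{abstract}

\maketitle

\section{Introduction}

\subsection{The main result}
Let $\cO$ be a field or a complete discrete valuation ring, with maximal ideal $\fp$, residue field $F$ and field of fractions $K$. Fix $e\ge2$ and $\xi\in\cO$ such that $\xi^e=1$ and $e$ is the least positive integer for which
\[
\pi:=1+\xi+\dots+\xi^{e-1}
\]
lies in $\fp$. Any field with an element of quantum characteristic $e$ is an example, with $\pi=0$. Another example is $\cO=\mZ_p$, $\xi=1$, $\pi=e=p$.

Let $\cH_n$ be the Iwahori--Hecke algebra of $\fS_n$ over $\cO$, with quadratic relation $(T_r-\xi)(T_r+1)=0$. For a composition $\la$ of $n$, put $m_\la=\sum_{w\in\fS_\la}T_w$ and $M^\la=\cH_nm_\la$. The \emph{$\xi$-Schur algebra} is $\End_{\cH_n}(\bigoplus_\la M^\la)^\op$, where $\la$ runs over the compositions with $n$ nonnegative parts. (Allowing more parts gives a Morita equivalent algebra.) An $e$-core $\rho$ and an integer $d\ge0$ with $n=|\rho|+de$ determine a block idempotent $b_{\rho,d}\in\cH_n$, and hence blocks
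\[
\cH_{\rho,d}=b_{\rho,d}\cH_n,\qquad
\cS_{\rho,d}=\End_{\cH_n}\Big(\bigoplus\nolimits_\la b_{\rho,d}M^\la\Big)^\op .
\]
These are called \emph{RoCK blocks} if $\rho$ is a Rouquier core for $d$ (Definition~\ref{def:rock}).

Chuang and Kessar~\cite{CK} showed that a RoCK block of a symmetric group with $d<p$ is Morita equivalent to $\cH_{\varnothing,1}\wr\fS_d$, over a discrete valuation ring; see~\cite{CM} for quantum analogues. Over a field and for all $d$, Evseev~\cite[Theorem 1.1]{Ev} identified this wreath product, up to Morita equivalence, with the truncation of $\cH_{\rho,d}$ by the idempotent $f_{\rho,d}=b_{\rho,0}b_{\rho,1}\cdots b_{\rho,d}$. Evseev and Kleshchev~\cite{EK2} then proved that the whole of $\cH_{\rho,d}$ over a field is Morita equivalent to a Turner double. Both results had been conjectured by Turner~\cite{Tu}. The block $\cH_{\rho,d}$ is in turn a truncation of $\cS_{\rho,d}$, and it is this larger algebra that we describe.

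Put $\ell=e-1$. Let $\Z$ be the $\mZ[t]$-algebra given by the quiver with vertex idempotents $\ze_0,\dots,\ze_\ell$ and arrows $\za_j\in\ze_{j+1}\Z\ze_j$, $\zb_j\in\ze_j\Z\ze_{j+1}$ for $0\le j<\ell$, subject to
\begin{equation}\label{eq:Z}
\za_j\za_{j-1}=0,\qquad \zb_{j-1}\zb_j=0,\qquad
\za_{j-1}\zb_{j-1}+\zb_j\za_j=t\ze_j\qquad(1\le j\le\ell),
\end{equation}
where $\za_\ell=\zb_\ell=0$. It is a superalgebra with odd arrows. Setting $t=0$ and replacing $\zb_j$ by $(-1)^j\zb_j$ gives the extended zigzag algebra. Let $\T(m,d)$ be the generalised Schur algebra that Kleshchev and Muth~\cite{KM1} attach to $\Z$ and the span of the $\ze_j$. Omitting the vertex $\ell$ gives a truncation $\D(m,d)=\bar1\,\T(m,d)\bar1$. These algebras, and the standard modules $\Delta(\bla)$ indexed by $e$-multipartitions of $d$, are defined in Section~\ref{sec:T}. We make $\cO$ a $\mZ[t]$-algebra by $t\mapsto\pi$.

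\begin{thm}\label{thm:main}
Let $\rho$ be a Rouquier core for $d$, and let $m\ge d$. For a partition $\la$ with core $\rho$ and weight $d$, let $\bla$ be its $e$-quotient, ordered as in Section~\ref{sec:rock}.
\begin{enumerate}[(i)]
\item There is a Morita equivalence between $\cS_{\rho,d}$ and $\T(m,d)_\cO$ which takes each Weyl module $\Delta(\la)$ to $\Delta(\bla)$.
\item There is a Morita equivalence between $\cH_{\rho,d}$ and $\D(m,d)_\cO$ which takes each Specht module $S^\la$ to $\bar1\Delta(\bla)$.
\item The algebra $f_{\rho,d}\cH_{\rho,d}f_{\rho,d}$ is Morita equivalent to $\cH_{\varnothing,1}\wr\fS_d$.
\end{enumerate}
\end{thm}

When $\cO$ is a field, (i) proves the conjecture of Kleshchev and Muth~\cite[\S7.9]{KM2}. Earlier evidence for it was that the extended zigzag Schur algebra is quasi-hereditary with the expected decomposition numbers~\cite{KM2}, has a double centraliser property~\cite{KM1} and is Ringel self-dual~\cite{KW}.

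Over a field, the equivalences in (ii) and (iii) are the theorems of \cite{EK2} and \cite{Ev}. The result of~\cite{EK2} is proved for the KLR algebra over $\mZ$. That integral form corresponds to $t=0$ and is not semisimple over $\mathbb Q$, so it does not describe $\mZ_p\fS_n$. To our knowledge, (ii) and (iii) over $\mZ_p$ are new for $d\ge p$.

Chuang and Rouquier constructed derived equivalences between blocks of equal weight, for symmetric groups over $\mZ_p$ and for $\xi$-Schur algebras over a field \cite[Theorem 7.2 and \S7.6]{CR}. Hence Theorem~\ref{thm:main} has the following consequence.

\begin{cor}
Let $d\ge1$. Every block of weight $d$ of a $\xi$-Schur algebra over a field $F$ is derived equivalent to $\T(d,d)_F$ with $t=0$. Every block of weight $d$ of $\mZ_p\fS_n$ is derived equivalent to $\D(d,d)_{\mZ_p}$ with $t=p$.
\end{cor}

Turner~\cite[Conjecture 178]{Tu} proposed a differently defined model for $\cS_{\rho,d}$. Its relation to the algebra of Kleshchev and Muth is a separate question (see~\cite{KM2,MW}), which is not considered here. Nor do we treat valuation rings in which $\xi^e\ne1$.

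\subsection{Outline of the paper}
Section~\ref{sec:rock} contains two lemmas on the abacus, and Section~\ref{sec:T} the properties of $\T(m,d)$ that we need. Section~\ref{sec:klr} recalls the Hu--Mathas presentation of $\cH_n$ as a deformed KLR algebra. In Section~\ref{sec:wreath} we take Evseev's isomorphism as input and lift it to the deformation.

Section~\ref{sec:hecke} gives the equivalence in (ii). The plan there is taken from~\cite{EK2}: truncate by Gelfand--Graev idempotents, compare with a generalised Schur algebra, and use symmetry to force equality. We carry it out by means of explicit merges and splits and a discriminant argument.

Section~\ref{sec:young} passes to the Schur algebra. The Young modules belonging to the last runner of the abacus turn out to be the tilting modules of a classical Schur algebra, in keeping with the Ringel dualities between adjacent runners found by Turner~\cite{Tu}. All other Young modules are obtained from these by induction. No uniqueness theorem for quasi-hereditary covers is used, which is why $e=2$ and $e=3$ need not be excluded.

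\subsection{General notation}
Modules are finitely generated left modules unless stated otherwise. A \emph{lattice} is an $\cO$-free module, and a submodule is \emph{pure} if the quotient is a lattice. A subscript $F$, $K$ or $\cO$ denotes extension of scalars. An idempotent is \emph{full} if it generates the unit ideal. We write $s_r=(r,r+1)$, and $x[r]$ for the tensor with $x$ in position $r$ and $1$ elsewhere. The conjugate of a partition $\nu$ is $\nu'$, and $K_{\nu\mu}$ is a Kostka number. The classical Schur algebra over $\cO$ is $S(m,k)$. Specht and Weyl modules are the cell modules of~\cite{Ma}.

\emph{Until the last paragraph of Section~\ref{sec:young}, we assume that $K$ has characteristic $0$.}

\section{RoCK blocks}\label{sec:rock}

We use abacus displays with runners $0,\dots,\ell$ and rows numbered downwards.

\begin{defi}\label{def:rock}
An $e$-core $\rho$ is a \emph{Rouquier core} for $d\ge1$ if it has a display in which each runner $i+1$ carries at least $d-1$ more beads than runner $i$.
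\end{defi}

Fix such a core and display, with $N$ beads, and regard all negative rows as occupied. The same display serves for every weight $k\le d$, so whatever we prove for $d$ also holds for such $k$. For $\la$ with core $\rho$, let $\la^{(j)}$ be the partition read from runner $j$, and put $\bla=(\la^{(0)},\dots,\la^{(\ell)})$. The \emph{label} of a node is its residue plus $N$, an element of $I=\mZ/e\mZ$. Thus advancing a bead by one position onto runner $i$ adds a node labelled $i$.

Consider the free abelian group with the partitions as an orthonormal basis. Let $\zf_i^{(k)}\mu$ be the sum of the partitions obtained from $\mu$ by adding $k$ nodes labelled $i$. For a \emph{divided word} $\bi=i_1^{(k_1)}\cdots i_s^{(k_s)}$, put $\zf_\bi=\zf_{i_s}^{(k_s)}\cdots\zf_{i_1}^{(k_1)}$. Removing all removable nodes with a given label from a core gives a core. Repeating this, we obtain a divided word $\br$ with $\zf_\br\varnothing=\rho$, which we fix.

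For $0\le j<\ell$, consider the word
\[
\bg_j=(0,\ \ell,\ell-1,\dots,j+2,\ 1,2,\dots,j+1),
\]
in which each label occurs once. Let $\bg_j^{(k)}$ be obtained from it by replacing each letter $i$ by $i^{(k)}$, and write $\zf_{j,k}$ for the corresponding operator. Formulas of the following kind appear in \cite{CT,LM,EK2}; we give a proof in our conventions.

\begin{lem}\label{lem:pieri}
Let $k\ge1$, and let $\mu$ have core $\rho$ and weight at most $d-k$. Then $\zf_{j,k}\mu$ is the sum of all partitions obtained by adding a horizontal strip to $\mu^{(j)}$ and a vertical strip to $\mu^{(j+1)}$, of total size $k$.
\end{lem}

\begin{proof}
Each label is used in only one step, so all coefficients are $0$ or $1$. Let $X_i$ be the set of occupied rows on runner $i$ of $\mu$. The Rouquier condition gives
\begin{equation}\label{eq:gap}
\min(\mZ\setminus X_{i+1})-\max X_i\ge k,
\end{equation}
so $X_0\subset\dots\subset X_\ell$. The first letter moves beads from a set $A$ of $k$ rows of runner $\ell$ to the rows $A+1$ of runner $0$. Since the $X_i$ are nested, the letters $\ell,\dots,j+2$ must act in the rows $A$, and the letters $1,\dots,j$ in the rows $A+1$. All this is possible exactly when $A\subset X_{j+1}$ and $(A+1)\cap X_j=\varnothing$. Runners $j$ and $j+1$ then carry $X_j\cup(A+1)$ and $X_{j+1}\setminus A$, and the others are as in $\mu$.

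The last letter moves beads from runner $j$ to runner $j+1$ in a set $B$ of $k$ rows. The available rows come from the maximal intervals $[u,v]$ of $A$. They are $u+1,\dots,v$, together with $u$ if $u\in X_j$, and $v+1$ if $v+1\notin X_{j+1}$. By~\eqref{eq:gap}, both $u$ and $v+1$ can be available only if $A=[u,v]$. Hence, for each interval, $B$ omits exactly one row $w$ of $[u,v+1]$. The net effect is that a bead of runner $j$ slides through empty positions from row $u$ to row $w$ (if $w>u$), and the beads in rows $w,\dots,v$ of runner $j+1$ each move down one row. This adds strips of the stated kind.

Conversely, suppose that the strips are given. Let $A'$ and $A''$ be the sets of rows $s$ such that a bead passes from row $s$ to row $s+1$ on runner $j$ and on runner $j+1$ respectively. All elements of $A'$ are less than $\max X_j+|A'|$, and by~\eqref{eq:gap} no element of $A''$ is. So $A=A'\sqcup A''$ and $B=A'\sqcup(A''+1)$ satisfy the conditions above and produce the given strips.
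\end{proof}

For $k\le d$, call a composition $\la$ of $|\rho|+ke$ \emph{high} if
\[
\la_1+\dots+\la_d\ge\rho_1+\dots+\rho_d+ke.
\]
This property is preserved by sorting the parts into decreasing order and by moving up in the dominance order.

\begin{lem}\label{lem:high}
The high partitions with core $\rho$ and weight $k\le d$ are the partitions $\rho+e\nu$ with $|\nu|=k$. The quotient of $\rho+e\nu$ is $(\varnothing,\dots,\varnothing,\nu)$.
\end{lem}

\begin{proof}
A partition with core $\rho$ contains $\rho$. It is therefore high exactly when it is obtained from $\rho$ by moving only the last $d$ beads. These beads all lie on runner $\ell$, and the number of beads on each runner is determined by the core.
\end{proof}

\section{The generalised Schur algebra}\label{sec:T}

\subsection{Bases and weights}
Put $\zc_j=\zb_j\za_j$. By the diamond lemma, applied to \eqref{eq:Z} with leading terms $\za\za$, $\zb\zb$ and $\za\zb$, the elements $\ze_j$ ($j\le\ell$) and $\za_j,\zb_j,\zc_j$ ($j<\ell$) form a basis of $\Z$. We grade $\Z$ by path length, with $\deg t=2$. Let $\bar\ze=1-\ze_\ell$ and $\bZ=\bar\ze\Z\bar\ze$, of rank $4\ell-2$. The nonzero products of basis elements other than the $\ze_j$ are
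\begin{equation}\label{eq:table}
\zb_j\za_j=\zc_j,\quad \za_j\zb_j=t\ze_{j+1}-\zc_{j+1},\quad
\za_j\zc_j=t\za_j,\quad \zc_j\zb_j=t\zb_j,\quad \zc_j^2=t\zc_j,
\end{equation}
where $\zc_\ell=0$.

Fix $m\ge d$. The group $\fS_d$ acts on the superalgebra $M_m(\Z)^{\ot d}$ by signed place permutations. Let $C$ be a multiset of $d$ elements $zE_{rs}$, where $z$ is in the above basis and $E_{rs}$ is a matrix unit, with no odd element repeated. Form the signed orbit sum of the tensor product of its members, taken in a fixed order, so that each arrangement of $C$ occurs once. Multiply it by the factorials of the multiplicities of the elements $\zc_jE_{rs}$ in $C$, and call the result $\eta_C$. The $\eta_C$ form a basis of a unital subalgebra $\T(m,d)$ of $(M_m(\Z)^{\ot d})^{\fS_d}$ \cite[Theorem 1]{KM1}. The same construction for $\bZ$ gives $\D(m,d)$.

A \emph{slot} is a pair $(j,s)$ with \emph{colour} $j\in\{0,\dots,\ell\}$ and $1\le s\le m$. Slots are ordered by decreasing colour and then by increasing $s$. A \emph{weight} $\al$ assigns nonnegative integers with sum $d$ to the slots. Let $1_\al=\eta_C$, where $C$ contains $\ze_jE_{ss}$ with multiplicity $\al(j,s)$. These are orthogonal idempotents with sum $1$. The nonzero values of $\al$, listed in order with their colours, form a \emph{coloured composition}, also denoted by $\al$. Weights with the same coloured composition give conjugate idempotents. A weight or coloured composition is \emph{restricted} if the colour $\ell$ does not occur, and \emph{thin} if no value exceeds $1$. If $\bar1$ is the sum of the $1_\al$ over restricted weights, then $\D(m,d)=\bar1\,\T(m,d)\bar1$.

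From now on $\Z$, $\bZ$, $\T=\T(m,d)$ and $\D=\D(m,d)$ are taken over $\cO$, unless another ring is indicated. Since $\pi\in\fp$, the algebra $\T_F$ is nonnegatively graded. Its degree zero part is
\[
\bigoplus_{d_0+\dots+d_\ell=d}S(m,d_0)_F\ot\dots\ot S(m,d_\ell)_F .
\]
So the simple $\T$-modules are indexed by their highest weights, which are the $e$-multipartitions $\bla$ of $d$, viewed as weights $(j,s)\mapsto\la^{(j)}_s$. The simple $\D$-modules are indexed by the restricted ones.

As in~\cite{KM2}, write $\bla\le\bnu$ if either the composition $(|\nu^{(\ell)}|,\dots,|\nu^{(0)}|)$ strictly dominates $(|\la^{(\ell)}|,\dots,|\la^{(0)}|)$, or these are equal and $\la^{(j)}\trianglelefteq\nu^{(j)}$ for all $j$. Denoting the indecomposable projective modules by $P(\bla)$, we have
\begin{equation}\label{eq:proj}
\T1_\bla\cong P(\bla)\oplus(\text{a sum of modules $P(\bnu)$ with }\bnu>\bla).
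\end{equation}
The \emph{standard module} is $\Delta(\bla)=\T1_\bla/\sum_{\bnu>\bla}\T1_\bnu\T1_\bla$.

\subsection{Wreath products}
Let $\W=\W_d=\Z^{\ot d}\rtimes\fS_d$ and $\bW=\bW_d=\bZ^{\ot d}\rtimes\fS_d$, formed with the sign rule for superalgebras. The symbol $\wr$ is reserved for wreath products without signs. Put $\varsigma=\sum_j(-1)^j\ze_j$ and $\ze_\bj=\ze_{j_1}\ot\dots\ot\ze_{j_d}$. A check of the relations shows that, for either sign $\zeta=\pm1$, there is an isomorphism $\W\to\Z\wr\fS_d$ given by
\begin{equation}\label{eq:desuper}
z[r]\mapsto(\varsigma[1]\cdots\varsigma[r-1])^{|z|}z[r],\qquad
s_r\mapsto\zeta\, s_r\sum_\bj(-1)^{j_rj_{r+1}}\ze_\bj,
\end{equation}
where $|z|$ is the parity of $z$ (cf.~\cite{EK1}).

For a coloured composition $\al$ with parts $\al_1,\al_2,\dots$ of colours $j_1,j_2,\dots$, put $\al!=|\fS_\al|$ and
\[
\eps_\al=(\ze_{j_1}^{\ot\al_1}\ot\ze_{j_2}^{\ot\al_2}\ot\cdots)\,\frac1{\al!}\sum_{w\in\fS_\al}w\ \in\W_K .
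\]
The invariant algebra $(M_m(\Z)^{\ot d})^{\fS_d}$ is the endomorphism algebra of the right $\W$-module $(\Z^m)^{\ot d}$ \cite[Theorem C]{EK1}. The image of $1_\al$ is generated by $v_\al=\bigotimes_{(j,s)}(\ze_jv_s)^{\ot\al(j,s)}$, where $v_1,\dots,v_m$ is the standard basis of $\Z^m$. Moreover, $v_\al\mapsto\eps_\al$ defines an isomorphism $v_\al\W_K\cong\eps_\al\W_K$. We obtain identifications
\begin{equation}\label{eq:idT}
1_\be\T_K1_\al=\eps_\be\W_K\eps_\al,
\end{equation}
compatible with products, in which $x$ corresponds to $w$ if $xv_\al=v_\be w$. If $\al$ and $\be$ are thin, then no factorials occur, and $1_\be\T1_\al=\eps_\be\W\eps_\al$.

\begin{lem}\label{lem:D}
The $\cO$-algebra $\D$ is symmetric. It is generated by elements which, under \eqref{eq:idT}, have the form
\begin{equation}\label{eq:gens}
\frac{\al!}{\tilde\al!}\,\eps_\be\,x\,\eps_\al\in1_\be\D1_\al .
\end{equation}
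Here $\tilde\al$ and $\tilde\be$ are coloured compositions refining $\al$ and $\be$, and one of the following holds:
\begin{enumerate}[(a)]
\item $\tilde\al=\tilde\be$ and $x=1$;
\item $\tilde\al$ has a part of size $1$ and colour $i$ occupying position $r$, giving that part the colour $j$ produces $\tilde\be$, and $x=z[r]$ with $z\in\ze_j\bZ\ze_i$.
\end{enumerate}
\end{lem}

\begin{proof}
Symmetry is a case of~\cite[Theorem 4]{KM1}, and is seen as follows. Work over $\mZ[t]$, and send $\zc_j$ to $(-1)^j$ and the other basis elements of $\bZ$ to $0$. By~\eqref{eq:table} this is a trace form. It induces a trace form on $M_m(\bZ)^{\ot d}$, which we divide by $d!$. The result takes values $0,\pm1$ on the $\eta_C$. At $t=0$ it pairs $\eta_C$ to $\pm1$ with $\eta_{C^*}$, and to $0$ with all other basis elements, where $*$ transposes matrix units and interchanges $\ze_j\leftrightarrow\zc_j$, $\za_j\leftrightarrow\zb_j$. As $\pi\in\fp$, the Gram determinant at $t=\pi$ is a unit.

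By~\cite[Theorem 4.13]{KM1}, $\D$ is generated by the subalgebra $\bigoplus\bigotimes_{j<\ell}S(m,d_j)$ and the elements $\Sigma(x)=\sum_rx[r]$ for $x\in M_m(\bZ)$. That subalgebra is generated by the $1_\al$ and their products with divided powers of Chevalley generators. Such a product moves some number of tensor factors from one slot to an adjacent slot of the same colour in all possible ways, so it has the form (a).

Taking commutators with the elements $\Sigma(\ze_jE_{rs})$, we see that $\Sigma(x)$ is only needed when $x$ is one of $\zc_jE_{ss}$, $\za_jE_{m1}$, $\zb_jE_{1m}$. Each of these takes a slot to itself or to an adjacent slot. Evaluating on $v_\al$ shows that $\Sigma(x)1_\al$ is zero or has the form (b), where $\tilde\al$ splits a part of size $1$ off the appropriate end of the part concerned.
\end{proof}

\subsection{The $\D$-module $\bar1\T$}\label{ss:h}
Let $\al$ be a weight. Write its coloured composition as a concatenation $\mu\be$, where $\mu$ has colour $\ell$ and size $k$, and $\be$ is restricted. Replacing $1_\al$ by a conjugate, we may assume that $\al(\ell-1,s)=0$ for $s\le k$. Let $\al'$ be the restricted weight obtained by deleting $\mu$ and putting $1$ in each of these $k$ slots.

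\begin{lem}\label{lem:h}
There is an element $h\in1_{\al'}\T1_\al$ such that:
\begin{enumerate}[(i)]
\item under \eqref{eq:idT}, $h$ is a nonzero multiple of $\zb_{\ell-1}^{\ot k}\eps_\mu\ot\eps_\be$;
\item $\D h=\bar1\T1_\al$;
\item left multiplication by $h$ is injective on $1_\al\T_F$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $n_1\le\dots\le n_k$ list each $s$ exactly $\al(\ell,s)$ times. Put $h=\eta_H$, where $H$ consists of the elements $\zb_{\ell-1}E_{s,n_s}$ for $s\le k$ and of $\al(j,s)$ copies of $\ze_jE_{ss}$ for each slot with $j<\ell$. Evaluation on $v_\al$ gives (i).

Let $\eta_C\in\bar1\T1_\al$. Since $\bar\ze\Z\ze_\ell=\cO\zb_{\ell-1}$, the multiset $C$ contains $k$ elements $\zb_{\ell-1}E_{r_s,n_s}$, which are distinct because they are odd. Replace them by the elements $\ze_{\ell-1}E_{r_s,s}$ to obtain $C'$. Each arrangement of $C'$ has a nonzero product with exactly one arrangement of $H$, and these products give each arrangement of $C$ once, up to sign. The factorials attached to $C$ and $C'$ agree. So $\eta_{C'}h=\pm\eta_C$, proving (ii).

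Let $\eta_C\in1_\al\T$. Left multiplication by $\zb_{\ell-1}$ takes the basis $\ze_\ell,\za_{\ell-1}$ of $\ze_\ell\Z$ to $\zb_{\ell-1},\zc_{\ell-1}$. Hence a nonzero product of an arrangement of $H$ with an arrangement of $C$ is, up to sign, a tensor of basis elements from which both arrangements can be recovered. Its $k$ new factors each have multiplicity one, so the factorials are unchanged. Thus the $h\eta_C$ are signed sums of nonempty, pairwise disjoint sets of basis elements. This proves (iii).
\end{proof}

For $t=0$, the next result is~\cite[Theorem 6]{KM1}.

\begin{prop}\label{prop:dc}
Right multiplication gives an isomorphism $\T\to\End_\D(\bar1\T)^\op$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:h}(iii), $\T_F$ acts faithfully on $\bar1\T_F$. So the map is injective with pure image, and it suffices to prove surjectivity over $K$. By~\eqref{eq:idT}, $\D_K$ is Morita equivalent to $\bW_K$, and $\bar1\T_K1_\al$ corresponds to $\bar\ze^{\ot d}\W_K\eps_\al$. It is therefore enough to show that $\End_{\bW_K}(\bar\ze^{\ot d}\W_K)^\op=\W_K$.

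Remove the signs by~\eqref{eq:desuper}. The module in question is induced from the $\bZ_K^{\ot d}$-module $(\bar\ze\Z_K)^{\ot d}$, and it restricts to $\bigoplus_{w\in\fS_d}(\bar\ze\Z_K)^{\ot d}w$. So Frobenius reciprocity reduces the claim to $d=1$. In that case $\Z_K$ acts faithfully on $\bar\ze\Z_K=\bZ_K\oplus K\zb_{\ell-1}$. As $\bZ_K$ is symmetric, the endomorphism algebra has dimension $(4\ell-2)+3=\dim\Z_K$.
\end{proof}

\section{Deformed KLR presentation of $\cH_n$}\label{sec:klr}

Let $o\in I$ be the label of the node $(1,1)$, and put $p_i(u,v)=v-u+\delta_{i+1,o}\,t$. Set $L_{ii}=0$ and
\[
L_{ij}(u,v)=p_i(u,v)^{\delta_{j,i+1}}\,p_j(v,u)^{\delta_{i,j+1}}\qquad(i\ne j).
\]
The KLR algebra $R_n$ over $\cO[t]$ \cite{KL,R1} is generated by orthogonal idempotents $e(\bi)$, $\bi\in I^n$, with sum $1$, elements $y_1,\dots,y_n$ commuting with these and with each other, and elements $\psi_1,\dots,\psi_{n-1}$. The element $\psi_r$ commutes with $y_s$ for $s\ne r,r+1$ and with $\psi_s$ for $|r-s|>1$. The remaining relations are
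\begin{gather*}
\psi_re(\bi)=e(s_r\bi)\psi_r,\qquad \psi_r^2e(\bi)=L_{i_ri_{r+1}}(y_r,y_{r+1})e(\bi),\\
(\psi_ry_{r+1}-y_r\psi_r)e(\bi)=(y_{r+1}\psi_r-\psi_ry_r)e(\bi)=\delta_{i_r,i_{r+1}}e(\bi),\\
(\psi_r\psi_{r+1}\psi_r-\psi_{r+1}\psi_r\psi_{r+1})e(\bi)=\delta_{i_r,i_{r+2}}
\frac{L_{i_ri_{r+1}}(y_r,y_{r+1})-L_{i_ri_{r+1}}(y_{r+2},y_{r+1})}{y_{r+2}-y_r}e(\bi).
\end{gather*}
We use the usual grading, with $\deg y_r=\deg t=2$, and write $\ot$ for the natural maps $R_n\ot R_{n'}\to R_{n+n'}$. Let $\cR_n$ be the quotient of $R_n$ by the relations $y_1^{\delta_{i_1,o}}e(\bi)=0$. At $t=0$ these are the algebras of~\cite{Ev}, with residues renamed as labels.

\begin{thm}\label{thm:klr}
\begin{enumerate}[(i)]
\item \cite[\S4, in particular Theorem 4.5]{KK} The $\cO[t]$-module $\cR_n$ is finitely generated and projective.
\item \cite[Theorem A]{HM} There are isomorphisms $\cR_n/(t-\pi)\cong\cH_n$, compatible with the embeddings $\cH_n\subset\cH_{n+1}$, under which the $e(\bi)$ lift the residue idempotents of the Jucys--Murphy elements.
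\end{enumerate}
\end{thm}

To obtain (ii) in this form, apply the cited theorem to the ring $\cO[v]_{(\fp,v-\xi)}$ with Hecke parameter $v$, and specialise $v$ to $\xi$, using $\xi^e=1$. Then change the signs of all $y_r$, and of those $\psi_re(\bi)$ with $i_r=i_{r+1}$. Compatibility with the embeddings holds because the generators are given by formulas independent of $n$.

The algebra $e(i^k)R_ke(i^k)$ is a nil-Hecke algebra, that is, a matrix algebra of size $k!$ over the symmetric polynomials. Fix a homogeneous primitive idempotent $e(i^{(k)})$ in it which projects its polynomial representation onto the symmetric polynomials. Taking tensor products defines $e(\bi)$ for every divided word $\bi$. By Theorem~\ref{thm:klr}(i), $e(\bi)\cR_ne(\bj)$ is a graded free $\cO[t]$-module. Ranks may be computed over $F$, where they are given by counting standard tableaux (see \cite[Theorem 4.1]{Ev} and \cite[Chapter 3]{Ma}). Thus
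\begin{equation}\label{eq:rank}
\rank e(\bi)\cR_ne(\bj)=\langle\zf_\bi\varnothing,\zf_\bj\varnothing\rangle,\qquad
\rank e(\bi)S^\la=\langle\zf_\bi\varnothing,\la\rangle .
\end{equation}

Let $R_{k\delta}$ be the summand of $R_{ke}$ in which every label occurs $k$ times. For $k\le d$, we map it to $\cR_{|\rho|+ke}$ by $x\mapsto e(\br)\ot x$, and we denote the images of $x$ in this algebra and in $\cH_{\rho,k}$ again by $x$. By \cite[Theorem 4.1, Lemmas 4.5 and 4.6]{Ev} and freeness, if $\bi^1,\dots,\bi^k$ are orderings of $I$, then
\begin{equation}\label{eq:zero}
e(\bi^1\cdots\bi^k)=0\ \text{ in }\cR_{|\rho|+ke}\quad\text{unless every $\bi^s$ begins with }0.
\end{equation}

\section{Wreath product relations in the deformed algebra}\label{sec:wreath}

In this section $\bZ$ and $\bW$ are taken over $\cO[t]$.

\subsection{The zigzag relations}
Let $Y_i\in R_\delta$ be the central element with $Y_ie(\bi)=y_re(\bi)$ when $i_r=i$. Put $\theta_i=p_i(Y_i,Y_{i+1})$, so that $\sum_i\theta_i=t$. For orderings $\bi,\bj$ of $I$, let $\psi_{\bj,\bi}\in e(\bj)R_\delta e(\bi)$ be the product of the $\psi_r$ along a reduced expression for the permutation taking $\bi$ to $\bj$. Say that this permutation \emph{reverses edge $i$} if it changes the relative order of $i$ and $i+1$. The braid relations hold without correction in $R_\delta$, so
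\begin{equation}\label{eq:edges}
\psi_{\bk,\bj}\psi_{\bj,\bi}=\psi_{\bk,\bi}\prod\theta_i,
\end{equation}
where the product is over the edges reversed by both permutations.

\begin{lem}\label{lem:zig}
Let $R'_\delta$ be the quotient of $R_\delta$ by the idempotents $e(\bi)$ with $i_1\ne0$. There is a graded (non-unital) homomorphism $\bZ\to R'_\delta$ given by
\[
\ze_j\mapsto e(\bg_j),\quad \za_j\mapsto\psi_{\bg_{j+1},\bg_j},\quad
\zb_j\mapsto\psi_{\bg_j,\bg_{j+1}},\quad \zc_j\mapsto\theta_{j+1}e(\bg_j).
\]
\end{lem}

\begin{proof}
In $\bg_j$, the letter $i\in\{0,\dots,\ell\}$ precedes $i+1$ exactly when $i\le j$. If $i<j$, move the letters $i+1,\dots,j$ to the front. If $i>j+1$, move the letters $i,i-1,\dots,j+2$ to the front. In either case only edge $i$ is reversed, and the new word does not begin with $0$. By~\eqref{eq:edges}, $\theta_ie(\bg_j)=0$ for $i\ne j,j+1$. Hence $(\theta_j+\theta_{j+1})e(\bg_j)=te(\bg_j)$. Moving the last letter to the front shows in the same way that $\theta_j\theta_{j+1}e(\bg_j)=0$.

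Passing from $\bg_j$ to $\bg_{j+1}$ reverses only edge $j+1$. So the images of $\zb_j\za_j$ and $\za_j\zb_j$ are $\theta_{j+1}e(\bg_j)$ and $\theta_{j+1}e(\bg_{j+1})$. The images of $\za_j$ and $\zb_j$ are killed by every $\theta_i$ with $i\ne j+1$, and so $\theta_{j+1}$ acts on them as $t$. Finally, $\psi_{\bg_{j+2},\bg_j}$ and $\psi_{\bg_j,\bg_{j+2}}$ vanish, since they factor through the word constructed above for $i=j+2$. This verifies the products in~\eqref{eq:table} and the vanishing of the others.
\end{proof}

\subsection{Lifting Evseev's isomorphism}
For $\bj\in\{0,\dots,\ell-1\}^d$ put $\ga_\bj=e(\bg_{j_1}\cdots\bg_{j_d})$. Let $\ga=\sum_\bj\ga_\bj$ and $\mathcal C=\ga\cR_{|\rho|+de}\ga$. By~\eqref{eq:zero}, Lemma~\ref{lem:zig} gives a homomorphism $\bZ^{\ot d}\to\mathcal C$, the tensor product being taken without signs. Let $\sigma_r$ be the product of the $\psi$'s along a reduced expression for the permutation which interchanges the $r$th and $(r+1)$st groups of $e$ strands.

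The following statement is obtained from results of~\cite{Ev} by truncating by $\ga$. There $\bar R_{d\delta}$ denotes the quotient of $R_{d\delta}$ at $t=0$ defined in~\cite[\S3.3]{Ev}; the map to $\cR_{|\rho|+de}/(t)$ factors through it.

\begin{thm}[Evseev]\label{thm:Ev}
Set $t=0$ and extend scalars to $\Bbbk\in\{F,K\}$.
\begin{enumerate}[(i)]
\item The algebra $\ga\bar R_{d\delta}\ga$ is nonnegatively graded. Its degree zero part is generated by the $\ga_\bj$ and the $\sigma_r\ga$.
\item There are $\kappa_j\in\Bbbk$, independent of $r$ and $d$, such that the maps of Lemma~\ref{lem:zig} and
\[
s_r\mapsto\tau_r:=\sum\nolimits_\bj(\sigma_r+\delta_{j_r,j_{r+1}}\kappa_{j_r})\ga_\bj
\]
define a homomorphism $\bZ_\Bbbk\wr\fS_d\to\ga\bar R_{d\delta}\ga$. If $e=2$, then $\kappa_0=1$.
\item The resulting map $\bZ_\Bbbk\wr\fS_d\to\mathcal C_\Bbbk$ is an isomorphism.
\end{enumerate}
\end{thm}

In detail, \cite[Proposition 5.4]{Ev} identifies $\bZ_\Bbbk$ with the truncation of the weight one algebra by $\sum_je(\bg_j)$. Then (i) follows from \cite[Corollary 6.6, Lemma 6.9]{Ev}, (ii) from the definition of $\tau_r$ there and \cite[Theorem 6.14 and its proof, Remark 6.15]{Ev}, and (iii) from \cite[Proposition 4.10, \S7.3]{Ev}. The field in~\cite{Ev} is assumed to contain an element of quantum characteristic $e$. Since $\tau_r$ is constructed over the prime field, the statements descend to $K$ from an extension containing one.

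\begin{thm}\label{thm:wreath}
The formulas of Theorem~\ref{thm:Ev}(ii) for $\Bbbk=K$ define an isomorphism of graded $\cO[t]$-algebras $\bZ\wr\fS_d\to\mathcal C$.
\end{thm}

\begin{proof}
The algebra $\mathcal C$ is graded free over $\cO[t]$, and it is nonnegatively graded by Theorem~\ref{thm:Ev}(iii). Hence
\begin{equation}\label{eq:low}
\mathcal C\to K\ot_\cO\mathcal C/t\mathcal C\quad\text{is injective in degrees $0$ and $1$.}
\end{equation}
Suppose that $d\ge2$. As $\tau_1^2=1$, one of $-\kappa_j\pm1$ is an eigenvalue of $\sigma_1\ga_{(j,\dots,j)}$ on the lattice $\mathcal C/t\mathcal C$. So $\kappa_j\in\cO$, and $\tau_r$ makes sense in $\mathcal C$. By~\eqref{eq:low}, the Coxeter relations hold in $\mathcal C$, as do the relations $\tau_rz[s]=z[s_r(s)]\tau_r$ for $z$ of degree at most $1$. If $e>2$, such elements $z$ generate $\bZ$, and we have a homomorphism.

If $e=2$, we must also treat $z=\zc_0$, for which we repeat Evseev's calculation with $t$ present. Number the four strands involved by $1,\dots,4$, and omit the idempotent $e(0101)$ on the right. It is killed by $\psi_1$ and $\psi_3$, by~\eqref{eq:zero}. For $\sigma=\psi_2\psi_1\psi_3\psi_2$, the relations give
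\begin{align*}
(y_2-y_1)\sigma&=\sigma(y_4-y_3)-\psi_2\psi_1\psi_2+\psi_2\psi_3\psi_2\\
&=\sigma(y_4-y_3)+(y_1-2y_2+y_3\pm t)+(y_2-2y_3+y_4\mp t).
\end{align*}
The terms in $t$ cancel, so $(y_2-y_1)(\sigma+1)=(\sigma+1)(y_4-y_3)$, which is the required relation.

In all cases, the image contains the $\sigma_r\ga$ and the image of $\bZ^{\ot d}$. These generate $\mathcal C/(\fp,t)\mathcal C$, by Theorem~\ref{thm:Ev} for $\Bbbk=F$. So the map is surjective by the graded Nakayama lemma. It is injective because the ranks agree.
\end{proof}

\subsection{Merges and splits}
For a restricted coloured composition $\al$ with colours $j_1,j_2,\dots$, let $\ga_\al=e(\bg_{j_1}^{(\al_1)}\bg_{j_2}^{(\al_2)}\cdots)$ be the Gelfand--Graev idempotent (cf.~\cite{EK2}). Let $\al^\circ$ be the thin refinement of $\al$. The operators below are of a familiar kind; see~\cite{MM} for a geometric treatment of related ones.

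\begin{lem}\label{lem:ms}
There are homogeneous elements $\zm_\al\in\ga_\al R_{d\delta}\ga_{\al^\circ}$ and $\zs_\al\in\ga_{\al^\circ}R_{d\delta}\ga_\al$, which are tensor products over the parts of $\al$, such that
\[
\zm_\al\zs_\al=\al!\,\ga_\al .
\]
If $\tilde\al$ refines $\al$, then $\zm_\al=\zm'\zm_{\tilde\al}$ and $\zs_\al=\zs_{\tilde\al}\zs'$ for some $\zm'\in\ga_\al R_{d\delta}\ga_{\tilde\al}$ and $\zs'\in\ga_{\tilde\al}R_{d\delta}\ga_\al$. If $\al$ is thin, then $\zm_\al=\zs_\al=\ga_\al$.
\end{lem}

\begin{proof}
It suffices to treat a single part, of size $k$ and colour $j$. Write $i\prec i'$ if $i$ precedes $i'$ in $\bg_j$. We use the faithful polynomial representation of $R_{k\delta}$ \cite[\S3.2]{R1}. It has one copy of $\mathrm{Pol}=\cO[t][y_{i,s}\mid i\in I,\,1\le s\le k]$ for each word, with $y_{i,s}$ attached to the $s$th occurrence of $i$. A crossing of equal labels acts as a divided difference. A crossing of labels $i\prec i'$ acts as $1$ if it puts $i$ first, and as multiplication by $L_{ii'}$ otherwise. The image of $\ga_{\tilde\al}$ is the ring of $(\fS_{\tilde\al})^e$-invariants in the relevant copy of $\mathrm{Pol}$.

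Let $\zm'$ sort the strands into the order $\prec$ by the shortest permutation and then apply, for each label, the divided difference of the longest minimal coset representative for $\fS_k/\fS_{\tilde\al}$. Let $\zs'$ be the diagram of the inverse of the sorting permutation. Both are to be multiplied by the appropriate idempotents. Then $\zs'$ acts as multiplication by
\[
q_{\tilde\al}=\prod_{i\prec i'}\ \prod_{s<s'}L_{ii'}(y_{i,s'},y_{i',s}),
\]
where $s$ and $s'$ lie in different parts of $\tilde\al$. Define $\zm_\al$ and $\zs_\al$ by taking $\tilde\al=\al^\circ$. The two factorisations hold in the polynomial representation, and hence in $R_{k\delta}$.

The product $\zm_\al\zs_\al$ acts on symmetric polynomials as multiplication by
\[
\pm\sum_{w\in(\fS_k)^e}w\Big(q_{\al^\circ}\Big/\prod_{i\in I}\prod_{s<s'}(y_{i,s'}-y_{i,s})\Big).
\]
The cyclic quiver has $e$ edges and $e$ vertices, so this polynomial has degree $0$. Evaluate it at $t=0$ and $y_{i,s}=x_s$, with $x_1,\dots,x_k$ independent variables. In the term indexed by $w=(w_i)$, an edge joining $i\prec i'$ contributes $\pm\prod_{s<s'}(x_{w_i(s')}-x_{w_{i'}(s)})$ to the numerator, with a sign independent of $w$. This vanishes unless $w_i=w_{i'}$. So only the $k!$ terms with all $w_i$ equal survive, and they have a common value $\pm1$. Change the signs of the splits where necessary.
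\end{proof}

\begin{prop}\label{prop:sm}
The sign $\zeta$ in \eqref{eq:desuper} can be chosen so that the isomorphism $\Theta\colon\bW\to\mathcal C$ obtained from Theorem~\ref{thm:wreath} satisfies
\[
\zs_\al\zm_\al=\Theta(\al!\,\eps_\al)
\]
for all restricted coloured compositions $\al$. The same sign serves in all weights $k\le d$.
\end{prop}

\begin{proof}
Both sides have degree $0$, so by~\eqref{eq:low} we may set $t=0$ and work over $K$. First let $\al$ be a single part, of colour $j$ and size $k$ with $2\le k\le d$. By Theorem~\ref{thm:Ev}, the idempotent $\zs_\al\zm_\al/k!$ of $\bar R_{k\delta}$ is the image of $\ze_j^{\ot k}g\in\bZ_K\wr\fS_k$ for an idempotent $g\in K\fS_k$. It is equivalent to $\ga_\al$. Since $\dim\ze_j\bZ_K\ze_j=2$, formula~\eqref{eq:rank} and Lemma~\ref{lem:pieri} give
\[
2^k\dim K\fS_kg=\langle\zf_{j,1}^k\rho,\zf_{j,k}\rho\rangle=\sum_{a=0}^k\binom ka=2^k .
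\]
So $g$ is the symmetriser or the antisymmetriser, and $\zm_\al\tau_1=\zeta_j\zm_\al$ for the corresponding sign $\zeta_j$.

Placing diagrams on consecutive groups of strands defines homomorphisms between the algebras $\bar R_{k\delta}$ which respect the elements $\tau_r$ \cite[Remark 6.15]{Ev}. Since $\zm_\al$ factors through the merge of the first two groups, $\zeta_j$ does not depend on $k$. If $j+1<\ell$, then $\langle\zf_{j+1,2}\rho,\zf_{j,2}\rho\rangle=0$ by Lemma~\ref{lem:pieri}. Therefore
\[
(1+\zeta_{j+1}s_1)(\za_j\ot\za_j)(1+\zeta_js_1)=0\quad\text{in }\bZ_K\wr\fS_2,
\]
which forces $\zeta_{j+1}=-\zeta_j$. Take $\zeta=\zeta_0$. Then $\Theta(s_r\ze_\bj)=\zeta_j\tau_r\ga_\bj$ whenever $j_r=j_{r+1}=j$. This proves the formula for one part. The general case follows by placing the parts side by side.
\end{proof}

\section{The block of the Hecke algebra}\label{sec:hecke}

We now set $t=\pi$ and write $\cH=\cH_{\rho,d}$.

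\begin{lem}\label{lem:orders}
Let $D\subset E$ be symmetric $\cO$-orders spanning the same finite-dimensional $K$-algebra $A$. Suppose that $\epsilon\in D$ is an idempotent which is full in $A$ and satisfies $\epsilon D\epsilon=\epsilon E\epsilon$. Then $D=E$.
\end{lem}

\begin{proof}
Let $\phi_D$ and $\phi_E$ be symmetrising forms. Then $\phi_E(x)=\phi_D(zx)$ for a central unit $z$ of $A$. Both forms restrict to symmetrising forms of $\epsilon D\epsilon$, so $z\epsilon$ is a unit of this order. Multiplication by $\epsilon$ is injective on the centre of $A$. Hence $z$ and $z^{-1}$ are integral over $\cO$, and multiplication by $z$ on $A$ has determinant in $\cO^\times$. It follows that the Gram determinant of $\phi_D$ is a unit on $E$ as well as on $D$. So the matrix of the inclusion $D\subset E$ has unit determinant.
\end{proof}

For restricted coloured compositions $\al$ and $\be$, define
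\begin{equation}\label{eq:idH}
\Phi\colon\ga_\be\cH_K\ga_\al\to\eps_\be\bW_K\eps_\al,\qquad
x\mapsto\frac1{\be!}\Theta^{-1}(\zs_\be x\zm_\al).
\end{equation}
By Lemma~\ref{lem:ms} and Proposition~\ref{prop:sm}, these maps are bijective and compatible with products.

\begin{thm}\label{thm:hecke}
The identifications \eqref{eq:idT} and \eqref{eq:idH} restrict to an isomorphism between $\D$ and $E=\bigoplus_{\al,\be}\ga_\be\cH\ga_\al$, where $\al$ and $\be$ run over the restricted weights. The functor
\[
G\colon\cH\text{-}\mathrm{mod}\to\D\text{-}\mathrm{mod},\qquad X\mapsto\bigoplus\nolimits_\al\ga_\al X,
\]
is an equivalence.
\end{thm}

\begin{proof}
We regard $\D$ and $E$ as orders in $\D_K$. For the elements $\zm'$ and $\zs'$ of Lemma~\ref{lem:ms}, we have
\[
\Phi(\zm')=\eps_\al,\qquad\Phi(\zs')=\frac{\al!}{\tilde\al!}\eps_\al .
\]
In case (b) of Lemma~\ref{lem:D}, place the image of $z$ on the $r$th group of strands and idempotents on the other parts. This gives an element of $\ga_{\tilde\be}\cH\ga_{\tilde\al}$ with image $\pm z[r]\eps_{\tilde\al}$ under $\Phi$. So each generator~\eqref{eq:gens} is, up to sign, the product of a split from $\al$ to $\tilde\al$, possibly one such element, and a merge from $\tilde\be$ to $\be$. Hence $\D\subset E$.

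The algebra $E$ is symmetric because $\cH$ is, and $\D$ is symmetric by Lemma~\ref{lem:D}. Let $\epsilon$ be the sum of the $1_\al$ over thin restricted weights. It is full in $\D_K$, since $m\ge d$ and $\eps_\al\in\eps_{\al^\circ}\bW_K\eps_{\al^\circ}$. For thin $\al$ and $\be$, the corresponding components of $\D$ and $E$ are both $\eps_\be\bW\eps_\al$, by Theorem~\ref{thm:wreath}. Lemma~\ref{lem:orders} gives $\D=E$.

It follows that the projective module $\bigoplus_\al\cH\ga_\al$ has as many nonisomorphic indecomposable summands as there are $\ell$-multipartitions of $d$. This is the number of simple $\cH$-modules (see the proof of \cite[Proposition 8.2]{Ev}), so the module is a progenerator.
\end{proof}

In particular, $\ga$ is full in $\cH_K$.

\section{Young modules}\label{sec:young}

We use the following standard facts; see \cite[Chapter 4]{Ma} and \cite[Chapter 4]{Do}. The indecomposable summands of the modules $M^\mu$ are the pairwise nonisomorphic \emph{Young modules} $Y^\la$, indexed by partitions. They are self-dual, for the duality $*$ defined by $T_w\mapsto T_{w^{-1}}$. If $\mu$ is a partition, then $M^\mu$ is the sum of $Y^\mu$ and of modules $Y^\la$ with $\la\triangleright\mu$. Reordering the parts of $\mu$ does not change the isomorphism class of $M^\mu$.

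The Schur functor takes the projective cover $P(\la)$ of $\Delta(\la)$ to $Y^\la$, and $\Delta(\la)$ to $S^\la$. So $Y^\la$ lies in the block of $\la$, has $S^\la$ as a quotient, and has a Specht filtration in which $S^\nu$ occurs $(P(\la):\Delta(\nu))$ times. Only partitions $\nu\trianglerighteq\la$ occur, and $\la$ occurs once.

Finally, inducing $M^\mu$ to $\cH_{n+1}$ gives $M^{(\mu,1)}$. Restricting it to $\cH_{n-1}$ gives the sum of the modules obtained by decreasing one part of $\mu$ by $1$.

\subsection{The last runner}
Let $\chi\colon\bZ\to\cO$ be the character of the module $\cO\zb_{\ell-1}$. It sends $\ze_{\ell-1}$ to $1$, $\zc_{\ell-1}$ to $\pi$, and the other basis elements to $0$.

Consider weight one. By~\eqref{eq:rank} and Lemma~\ref{lem:pieri}, the $\bZ$-module $\ga S^{\rho+(e)}$ has rank one, and $\ze_{\ell-1}$ acts on it as $1$. If $e>2$, its character is $\chi$, because the arrows act as $0$ and $\zc_{\ell-1}=\pi\ze_{\ell-1}-\za_{\ell-2}\zb_{\ell-2}$. If $e=2$, then $\zc_0$ acts as $0$ or $\pi$. If necessary, we precompose the map of Lemma~\ref{lem:zig} with the automorphism $\zc_0\mapsto t-\zc_0$. Then $\Theta$ remains an isomorphism satisfying Proposition~\ref{prop:sm}, and Section~\ref{sec:hecke} is unaffected. So we may assume that the character is $\chi$ in all cases.

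In this subsection we work in a fixed weight $k$, where $1\le k\le d$, and $\cH,\D,\ga,G$ refer to that weight. The character $\chi$ induces surjections $\D\to S:=S(m,k)$ and $\bW_{k,K}\to K\fS_k$, which correspond to each other under~\eqref{eq:idT}. Let $\cL$ be the category of $\cH$-lattices $X$ for which the action of $\D$ on $GX$ factors through $S$. Thus $G$ identifies $\cL$ with the category of $S$-lattices. Membership of $\cL$ can be tested over $K$, where $\D_K$ is Morita equivalent to $\bW_{k,K}$. Hence $X\in\cL$ if and only if $\bZ^{\ot k}$ acts on $\ga X$ through $\chi^{\ot k}$.

\begin{lem}\label{lem:inL}
If $\la$ is a high composition of $|\rho|+ke$, then $b_{\rho,k}M^\la\in\cL$.
\end{lem}

\begin{proof}
The restriction of $M^\la$ to $\cH_{|\rho|+e}$ is a sum of modules $M^\mu$ with $\mu$ high. By Lemma~\ref{lem:high}, its component in $\cH_{\rho,1}$ is a sum of copies of $Y^{\rho+(e)}=S^{\rho+(e)}$. So the first tensor factor of $\bZ^{\ot k}$ acts on $\ga M^\la$ through $\chi$. The other factors are conjugate to the first under $\fS_k$.
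\end{proof}

Write $\Delta_S(\nu)$ and $\nabla_S(\nu)$ for the Weyl and dual Weyl modules of $S$.

\begin{lem}\label{lem:specht}
For each partition $\nu$ of $k$, we have
\[
G(S^{\rho+e\nu})\cong\nabla_S(\nu'),\qquad G((S^{\rho+e\nu})^*)\cong\Delta_S(\nu').
\]
\end{lem}

\begin{proof}
By Lemma~\ref{lem:inL}, $S^{\rho+e\nu}\in\cL$. By~\eqref{eq:rank} and Lemma~\ref{lem:pieri}, for $\al$ of colour $\ell-1$ the rank of $\ga_\al S^{\rho+e\nu}$ is the number of ways to build $\nu$ from vertical strips of sizes $\al_1,\al_2,\dots$. This number is $K_{\nu'\al}$. So $G(S^{\rho+e\nu})_K$ is the simple module of highest weight $\nu'$ for the split semisimple algebra $S_K$. Consequently the $S_K^{\rho+e\nu}$ are absolutely simple and pairwise nonisomorphic, and a lattice $X$ lies in $\cL$ exactly when $X_K$ is a direct sum of such modules. Simple modules of a cellular algebra are self-dual, so $\cL$ is closed under duality.

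Let $J$ be the ideal of $\cH$ generated by the elements $b_{\rho,k}m_\la$ for high partitions $\la$. Choose a total order on the partitions $\nu$ of $k$ refining dominance. The Murphy basis shows that $J$ is pure in $\cH$ and has a filtration with factors $(S^{\rho+e\nu})^{\oplus n_\nu}$, where $n_\nu=\rank S^{\rho+e\nu}$ and larger $\nu$ occur lower down. By Lemma~\ref{lem:inL}, $J\in\cL$. Since $\cH_K$ is symmetric, its socle contains $S_K^{\rho+e\nu}$ exactly $n_\nu$ times. Therefore $J$ is the largest submodule of $\cH$ lying in $\cL$. In other words, $GJ=\Hom_\D(S,G\cH)$.

Now $G\cH$ is projective and $\D$ is symmetric. So $GJ$ is a summand of a sum of copies of $\Hom_\D(S,\Hom_\cO(\D,\cO))\cong\Hom_\cO(S,\cO)$. It therefore has a filtration whose factors are sums of copies of the $\nabla_S(\nu')$. As conjugation reverses dominance, larger $\nu$ can again be placed lower down. The terms of our two filtrations of $GJ$ are pure and span the same sums of isotypic components over $K$. So the filtrations coincide, and the Krull--Schmidt theorem gives the first isomorphism.

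Dually, $J^*$ is the largest quotient of $\cH^*\cong\cH$ lying in $\cL$. Hence $G(J^*)\cong S\ot_\D G\cH$ is a projective $S$-module. Its Weyl filtration and the dual of the filtration of $J$ both have larger $\nu$ higher up. Comparing them as before gives the second isomorphism.
\end{proof}

\begin{prop}\label{prop:tilt}
For every composition $\mu$ of $k$, there is a direct sum $X_\mu$ of Young modules $Y^{\rho+e\nu}$ such that
\[
GX_\mu\cong\Lambda^\mu:=\Lambda^{\mu_1}(\cO^m)\ot\Lambda^{\mu_2}(\cO^m)\ot\cdots .
\]
\end{prop}

\begin{proof}
Each $Y^{\rho+e\nu}$ lies in $\cL$, is self-dual, and is filtered by Specht modules of high partitions. By Lemma~\ref{lem:specht}, $GY^{\rho+e\nu}$ has both a dual Weyl filtration and a Weyl filtration. It is thus an indecomposable tilting $S$-module. Such modules are classified by the partitions of $k$ \cite[Propositions 4.26 and 4.27]{R2}, so every one of them arises in this way. Finally, $\Lambda^\mu$ is a tilting module (see~\cite{Do}).
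\end{proof}

\subsection{Induction}
We return to weight $d$. Let $\al=\mu\be$, $k=|\mu|$ and $\al'$ be as in \S\ref{ss:h}. If $k=0$, put $Y_\al=\cH\ga_\al$. Otherwise, note that the idempotent $b_{\rho,k}\ot\ga_\be\in\cH$ commutes with $\cH_{\rho,k}$, and put
\[
Y_\al=\cH(b_{\rho,k}\ot\ga_\be)\ot_{\cH_{\rho,k}}X_\mu .
\]
In the first case $Y_\al$ is a summand of the regular module. In the second it is a summand of the module induced from $X_\mu$. So $Y_\al$ is always a direct sum of Young modules.

\begin{prop}\label{prop:ind}
There is an isomorphism of $\D$-modules $GY_\al\cong\bar1\T1_\al$.
\end{prop}

\begin{proof}
For $k=0$ this is Theorem~\ref{thm:hecke}, so let $k\ge1$. We exhibit both modules as quotients of $\D1_{\al'}$. Since both are lattices, it is then enough to show that the kernels agree over $K$.

Let $\omega$ be the composition $(1^k)$ with colour $\ell-1$, so that $\al'=\omega\be$. The $S(m,k)$-module $\Lambda^\mu$ is generated by the image $v$ of $v_1\ot\dots\ot v_k$, which we regard as an element of $\ga_\omega X_\mu$. Let $\cN$ be the annihilator of $v$ in $\bW_{k,K}\eps_\omega$. The module $\bW_{k,K}v$ is induced from the sign representation $Kv$ of $\fS_\mu$ to $\fS_k$, with $\bZ^{\ot k}$ acting through $\chi^{\ot k}$. The same description applies to the module generated by $\zb_{\ell-1}^{\ot k}\eps_\mu\in\W_{k,K}$, since $\zb_{\ell-1}$ is odd and hence
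\[
w\,\zb_{\ell-1}^{\ot k}=\sgn(w)\,\zb_{\ell-1}^{\ot k}\,w\qquad(w\in\fS_k).
\]
So $\cN$ is also the annihilator of $\zb_{\ell-1}^{\ot k}\eps_\mu$ in $\bW_{k,K}\eps_\omega$.

By Lemma~\ref{lem:h}(ii), right multiplication by $h$ maps $\D1_{\al'}$ onto $\bar1\T1_\al$. The algebra $\bW_d$ is free as a right module over $\bW_k\ot\bW_{d-k}$. So by Lemma~\ref{lem:h}(i), the kernel of this map over $K$ is
\begin{equation}\label{eq:ker}
\bigoplus\nolimits_{\vartheta}\eps_\vartheta\bW_{d,K}(\cN\ot\eps_\be),
\end{equation}
where $\vartheta$ runs over the restricted weights.

On the other side, $v$ generates $X_\mu$. As $\ga$ is full in $(\cH_{\rho,k})_K$, the kernel of $(\cH_{\rho,k})_K\ga_\omega\to(X_\mu)_K$ is generated by $\Theta(\cN)$. By right exactness of the tensor product, $Y_\al$ is a quotient of $\cH\ga_{\al'}$, and the kernel over $K$ is generated by $\Theta(\cN)\ot\ga_\be$. The maps $\Theta$ in weights $k$ and $d$ are given by the same formulas on the first $k$ groups of strands. Together with Proposition~\ref{prop:sm}, this shows that
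\[
\Phi(\Theta(x)\ot\ga_\be)=x\ot\eps_\be\qquad(x\in\ze_\bj\bW_{k,K}\eps_\omega).
\]
So $G$ takes this kernel to~\eqref{eq:ker} as well.
\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{thm:main}}
The isomorphism classes of $Y_\al$ and $\bar1\T1_\al$ depend only on the coloured composition of $\al$, so Proposition~\ref{prop:ind} applies to all weights. Let $Y=\bigoplus_\al Y_\al$. Then $GY\cong\bar1\T$, and Proposition~\ref{prop:dc} gives
\[
\End_\cH(Y)^\op\cong\T .
\]
Hence the number of nonisomorphic indecomposable summands of $Y$ is the number of $e$-multipartitions of $d$. This is also the number of Young modules in the block. So $Y$ and $\bigoplus_\la b_{\rho,d}M^\la$ have the same indecomposable summands, and $\cS_{\rho,d}$ is Morita equivalent to $\T$.

Next we match the labels. Define $\ch Y^\la=\sum_\nu(P(\la):\Delta(\nu))\,\nu$, and extend additively to direct sums. Then $\ch M^\mu=\sum_\nu K_{\nu\mu}\,\nu$, and the classes of the $M^\mu$ span the split Grothendieck group of Young modules. By the Pieri rule, induction acts on $\ch$ as $\sum_i\zf_i^{(1)}$. Separating blocks, we see that $i$-induction acts as $\zf_i^{(1)}$, and so its divided powers act as the $\zf_i^{(k)}$. Also $\ch X_\mu=\sum_\nu K_{\nu\mu}(\rho+e\nu)$, by Lemma~\ref{lem:specht} and the decomposition of $\Lambda^\mu_K$. Lemma~\ref{lem:pieri} now yields
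\[
\ch Y_\bla=\la+(\text{a sum of partitions $\nu$ with }\bnu>\bla).
\]
Indeed, a term either uses a nonempty vertical strip, which moves size to a later runner, or has a product of Kostka numbers as its coefficient.

Let $A$ be the matrix of multiplicities of the $Y^\nu$ in the $Y_\bla$, and let $B$ be the matrix of the $\ch Y^\la$. We have shown that $AB$ is unitriangular for $\le$. Both factors have nonnegative integer entries, and $B$ has diagonal entries $1$. It follows that $A$, and then $B$, is unitriangular for $\le$. By~\eqref{eq:proj} and downward induction, $P(\la)$ corresponds to $P(\bla)$.

By the triangularity of $B$, the kernel of $P(\la)\to\Delta(\la)$ is filtered by modules $\Delta(\nu)$ with $\bnu>\bla$. For such $\nu$, the lattice $\Hom(P(\nu),\Delta(\la))$ has rank $(P(\nu):\Delta(\la))=0$. So the kernel is the sum of the images of all maps from these $P(\nu)$ to $P(\la)$. Therefore $\Delta(\la)$ corresponds to $\Delta(\bla)$, proving (i).

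Under this equivalence the Schur functor becomes $Y\ot_\T-$, and its composite with $G$ is multiplication by $\bar1$. With Theorem~\ref{thm:hecke}, this proves (ii).

For (iii), apply Theorems~\ref{thm:wreath} and~\ref{thm:hecke} to the empty core in weight one. They show that $\ga^1=\sum_je(\bg_j)$ is full in $\cH_{\varnothing,1}$, with truncation $\bZ$. Over $F$, the isomorphism of \cite[Theorem 3.4]{Ev} matches $\ga$ with the full idempotent $e(\br)\ot(\ga^1)^{\ot d}$ of $\cH_{\rho,0}\ot(\cH_{\varnothing,1}\wr\fS_d)$. By Nakayama's lemma, $\ga$ is full in $f_{\rho,d}\cH f_{\rho,d}$. So by Theorem~\ref{thm:wreath}, both algebras in (iii) are Morita equivalent to $\bZ\wr\fS_d$.

It remains to treat the case where $K$ has characteristic $p>0$. Then $\xi$ lies in a finite subfield of $\cO$, and $\pi=0$. Either $\xi=1$ and $e=p$, or $\xi$ has order $e$ and $p\nmid e$. In both cases there are a primitive $e$th root of unity $\hat\xi$ over $\mathbb Q_p$ and a homomorphism $\mZ_p[\hat\xi]\to\cO$ sending $\hat\xi$ to $\xi$. The theorem has been proved for $(\mZ_p[\hat\xi],\hat\xi)$. All the algebras and modules in its statement commute with this base change, so it holds for $(\cO,\xi)$. \qed

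\end{document}
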